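\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\diff}{\mathop{}\!\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\om}{\omega}
\newcommand{\vp}{\varphi}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ddt}{\frac{\diff}{\diff t}}

\title{On the energy cascade and enhanced dissipation for axisymmetric, swirl-free flows in three and higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

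\begin{abstract}
We study axisymmetric, swirl-free flows in $\R^d$, $d\geq 3$, whose vorticity is odd in $z$ and nonnegative for $z>0$, as in a head-on collision of vortex rings. We prove a Morawetz estimate for all such flows, uniformly in the viscosity. It follows that every such solution of the Euler equation either blows up or sends all of its kinetic energy to arbitrarily small scales at an algebraic rate. It also follows that every such smooth solution of the unforced Navier--Stokes equation satisfies $\|u(t)\|_{L^2}^2\leq C\nu^{-1/(d-1)}t^{-1}$, with $C$ independent of $\nu$. In three dimensions, where the solutions are global, any fixed datum in this class therefore loses its energy in a time $O(\nu^{-1/2})$, far below the diffusive time $\nu^{-1}$. We also obtain new lower bounds on vortex stretching, and a local energy decay theorem which requires neither oddness nor a sign.
\end{abstract}

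\tableofcontents

\section{Introduction}

An incompressible fluid filling $\R^d$, with viscosity $\nu\geq 0$ and no external force, evolves by
\begin{equation}\label{NS}
\p_t u+(u\cdot\nabla)u+\nabla p=\nu\Delta u,\qquad \nabla\cdot u=0.
\end{equation}
This is the Euler equation when $\nu=0$ and the Navier--Stokes equation when $\nu>0$. Smooth solutions obey the energy equality
\begin{equation}\label{Energy}
\|u(t)\|_{L^2}^2+2\nu\int_0^t\|\nabla u(\tau)\|_{L^2}^2\diff\tau=\|u^0\|_{L^2}^2.
\end{equation}
In two dimensions $\|\nabla u\|_{L^2}$ cannot grow, so energy cannot move to small scales, and a fixed datum keeps its energy for a time of order $\nu^{-1}$. In three dimensions, vortex stretching is expected to drive a cascade of energy to small scales and so to speed up dissipation. We will prove that both phenomena occur, for all of the energy, for every datum in a classical family of flows.

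Write $x=(x',z)\in\R^{d-1}\times\R$, $r=|x'|$, and $k=d-2$. A velocity is axisymmetric and swirl-free if $u=u_r(r,z)e_r+u_z(r,z)e_z$. Its scalar vorticity $\om=\p_ru_z-\p_zu_r$ then satisfies
\begin{equation}\label{VortEq}
\p_t\om+\p_r(u_r\om)+\p_z(u_z\om)
=\nu\left(\p_r\Big(\p_r\om+\frac kr\om\Big)+\p_z^2\om\right),
\end{equation}
and when $\nu=0$ the ratio $\om/r^k$ is transported. For $d=3$, smooth decaying solutions are global for every $\nu\geq0$, by work of Ladyzhenskaya \cite{Lady} and of Ukhovskii and Yudovich \cite{UY}. For $\nu=0$ this has been extended to $d\leq6$ in \cite{CJL,MT,LJ,SWZ}, whereas data with vorticity of low H\"older regularity can blow up \cite{Elgindi,SWZZ}.

The standard configuration for vortex stretching is the following.

\begin{definition}
A divergence free, axisymmetric, swirl-free field $u\in\bigcap_sH^s(\R^d)$ is \emph{admissible} if the functions $\p_iu_j-\p_ju_i$ are Schwartz class. It is \emph{anti-parallel} if, in addition, $\om$ is odd in $z$ and $\om\geq0$ on the quadrant $\Pi=\{r>0,\ z>0\}$. For an anti-parallel field we set
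\begin{equation}\label{KI}
K=\int_\Pi r^k|u|^2\diff r\diff z,\qquad
I=\int_\Pi\vp_0\,\om\diff r\diff z,\qquad
\vp_0(r,z)=\int_0^z(r^2+s^2)^{k/2}\diff s.
\end{equation}
\end{definition}

Thus $K$ is a multiple of the kinetic energy, and $I$ may be thought of as an outward impulse. We write $K_0$ and $I_0$ for their initial values. In the theorems below, $d\geq3$, $u$ is the smooth solution of \eqref{NS} on its maximal interval $[0,T_{max})$, and $C_d,c_d$ are positive constants depending only on $d$.

Miller and Tsai \cite{MT} showed that a nonzero anti-parallel Euler flow must blow up if a fraction $(1+\epsilon)/d$ of its energy stays in the component $u_z$. They took this as evidence that these flows become increasingly singular as $d$ grows. The results below make no assumption on the evolution. They rest on the following estimate, of the kind introduced by Morawetz \cite{Morawetz} for wave equations.

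\begin{theorem}\label{MorawetzThm}
Let $\nu\geq0$ and let $u^0$ be anti-parallel. Then for all $L>0$,
\begin{equation}\label{Morawetz}
\int_0^{T_{max}}\int_{|x|<L}|u(x,t)|^2\diff x\diff t\leq C_d\,I_0\,L.
\end{equation}
\end{theorem}

In the sense of time averages, this says that all of the energy moves away from the origin at least linearly in time. It can only do so by passing to small scales. Let $P_{\leq N}$ be the Fourier projection onto $\{|\xi|\leq N\}$.

\begin{theorem}\label{CascadeThm}
Let $\nu\geq0$ and let $u^0\neq0$ be anti-parallel. Then for all $N>0$ and $0<t<T_{max}$,
\begin{align}
\|P_{\leq N}u(t)\|_{L^2}&\leq C_d\,N\,I_0\,(I_0t)^{-\frac{d-2}{2d+2}},\label{CascadePoint}\\
\frac1t\int_0^t\|P_{\leq N}u(\tau)\|_{L^2}^2\diff\tau&\leq C_d\left(\frac{I_0^d\,N^2}{t^{d-2}}\right)^{\frac1{d-1}}.\label{CascadeMean}
\end{align}
\end{theorem}

When $\nu=0$ the energy is conserved. Every global anti-parallel Euler flow therefore has a complete forward cascade: no energy is left at any bounded range of frequencies, and $\|u(t)\|_{\dot H^s}\to\infty$ for every $s>0$. On average in time, the energy is found at frequencies of order $t^{(d-2)/2}$ or higher. For $\nu>0$ the cascade forces rapid dissipation.

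\begin{theorem}\label{DissipationThm}
Let $\nu>0$ and let $u^0$ be anti-parallel. Then for all $0<t<T_{max}$,
\begin{equation}\label{Dissipation}
\|u(t)\|_{L^2}^2\leq C_d\,\frac{I_0^{\frac d{d-1}}}{\nu^{\frac1{d-1}}\,t}.
\end{equation}
In particular, when $d=3$ we have $\|u(t)\|_{L^2}^2\leq C I_0^{3/2}\nu^{-1/2}t^{-1}$ for all $t>0$.
\end{theorem}

\begin{remark}
Fix a nonzero anti-parallel datum in $\R^3$ and $0<\epsilon<1$, and let $T_\epsilon(\nu)$ be the time at which only a fraction $\epsilon$ of the energy remains. Theorem \ref{DissipationThm} and Proposition \ref{SharpProp} show that for $\nu\leq1$,
\[
\nu^{-1/3}\lesssim T_\epsilon(\nu)\lesssim\nu^{-1/2}.
\]
Proposition \ref{SharpProp} also shows that, when $d=3$, the power of $\nu$ in \eqref{Dissipation} is optimal among bounds depending on the datum only through $I_0$.

Enhanced dissipation has been studied extensively for passive scalars; see \cite{CKRZ}. For the three dimensional Navier--Stokes equation, Jeong and Yoneda \cite{JY} obtained it from vortex stretching for specially constructed data on a torus which depend on $\nu$. Bru\`e and De Lellis \cite{BDL} obtained anomalous dissipation using forces which depend on $\nu$. In Theorem \ref{DissipationThm} there is no force and no boundary, the datum is fixed and arbitrary within the class, and the estimate concerns the whole energy.
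\end{remark}

The Morawetz estimate also gives lower bounds on vortex stretching which hold at every large time.

\begin{theorem}\label{StretchThm}
Let $\nu=0$ and let $u^0\neq0$ be anti-parallel. There is a time $t_0$, given in \eqref{t0}, such that for all $t_0\leq t<T_{max}$,
\begin{equation}\label{Stretch}
\int_{\Pi\cap\{r>c_dK_0t/I_0\}}r^{k/2}\om(r,z,t)\diff r\diff z\geq c_dK_0^{1/2}.
\end{equation}
Consequently $\int_\Pi r^{d-1}\om\diff r\diff z\gtrsim t^{d/2}$. If $\om^0$ has compact support, then also $\|\om(t)\|_{L^p}\gtrsim t^{(d-2)/2}$ for all $1\leq p\leq\infty$.
\end{theorem}

\begin{remark}
For $d=3$, the moment $\int_\Pi r^2\om$ was bounded below by $t^{2/15-\epsilon}$ by Choi and Jeong \cite{CJ}, by $t^{3/4-\epsilon}$ by Gustafson, Miller and Tsai \cite{GMT}, who also treated $d\geq4$, and by $t/\log t$ by Egamberganov and Yao \cite{EY}.

The work closest to ours is that of Cao, Fan and Qin \cite{CFQ}, which we quote from the accounts in \cite{PJMW,Eg}. For the three dimensional Euler equation they found several decreasing mixed moments, one of which is $I$. They proved the lower bound $t^{3/2}(\log t)^{-5/2}$ for the radial moment. For vortex patches they showed that $\|\om(t)\|_{L^\infty}$ grows at least like $t^{3/4}(\log t)^{-5/4}$ at all large times, and linearly at most times. Theorem \ref{StretchThm} removes the logarithm from the moment bound, covers all dimensions, and gives linear growth for every anti-parallel patch at all large times (Corollary \ref{PatchCor}).

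The largest possible rate is $t^{4/3}$, as predicted by Childress \cite{Childress} and proved by Lim and Jeong \cite{LJ}. Del Pino, Juneman, Musso and Wei \cite{PJMW} recently constructed a particular pair of patches which attains it.
\end{remark}

A weaker form of local energy decay survives when oddness and the sign condition are both dropped.

\begin{theorem}\label{GeneralThm}
Let $\nu=0$, let $u^0$ be admissible with $\om^0/r^k\in L^\infty$, and suppose $T_{max}=\infty$. (The last two conditions are automatic when $d=3$.) For every $R\geq1$ there is a constant $C=C(u^0,R)$ such that for all $L\geq1$ and $T>0$,
\begin{equation}\label{General}
\frac1T\int_0^T\int_{\{r<R,\ |z|<L\}}|u|^2\diff x\diff t\leq C\left(\frac LT+\frac1L\right)^{1/4}.
\end{equation}
In particular, unless $u=0$, the orbit $\{u(t):t\geq0\}$ is not precompact in $L^2$, so $u$ is not periodic or almost periodic in time.
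\end{theorem}

For steady solutions the last statement goes back to Jiu and Xin \cite{JX}. It is false in the presence of swirl, by Gavrilov's compactly supported steady flows \cite{Gavrilov}.

Section \ref{DefSection} fixes notation, and Section \ref{MomentSection} computes the evolution of moments of the vorticity. Section \ref{SignSection} contains the estimates which use the sign of $\om$. The key one is Proposition \ref{Coercive}. The decay of $I$ directly controls only the component of $u$ perpendicular to $x$, and this proposition shows that it controls the full velocity away from the plane $z=0$. Theorem \ref{MorawetzThm} is proved in Section \ref{MorawetzSection}, Theorems \ref{CascadeThm} and \ref{DissipationThm} in Section \ref{CascadeSection}, Theorem \ref{StretchThm} in Section \ref{StretchSection}, and Theorem \ref{GeneralThm} in Section \ref{GeneralSection}.

\begin{remark}
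We do not decide whether smooth Euler flows in this class can blow up when $d\geq7$, and we do not address whether $T_{max}=\infty$ when $\nu>0$ and $d\geq4$. What the theorems give is an unconditional, quantitative form of the dependence on dimension suggested in \cite{MT}. As $d\to\infty$, the cascade exponent $(d-2)/2$ tends to infinity, and the exponent of $\nu$ in \eqref{Dissipation} tends to zero, the value corresponding to anomalous dissipation.
\end{remark}

\section{Definitions and notation}\label{DefSection}

Unless stated otherwise, $C$ and $c$ are positive constants depending only on $d$. Integrals over $\Pi$ and its subsets are taken with respect to $\diff r\diff z$. The norms $\|\cdot\|_{L^p}$ of velocities and vorticities are taken over $\R^d$. On scalar functions, the subscripts $r$ and $z$ denote derivatives, while $u_r$ and $u_z$ are components.

Let $\rho=|x|$, and write $r=\rho\cos\theta$, $z=\rho\sin\theta$. The components of $u$ along and across the ray from the origin are
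\[
u_\parallel=\frac{ru_r+zu_z}{\rho},\qquad u_\perp=\frac{ru_z-zu_r}{\rho}.
\]

We use the stream function as in \cite[Appendix A]{MT}, with the opposite sign. If $u$ is admissible, then $\om/r$ can be regarded as a Schwartz function on $\R^{d+1}\times\R$ which is radial in the first $d+1$ variables. Let $\eta=(-\Delta_{\R^{d+2}})^{-1}(\om/r)$ be its Newtonian potential, and let $\psi=r^{k+1}\eta$. Then
\begin{equation}\label{Stream}
r^ku_r=\psi_z,\qquad r^ku_z=-\psi_r,\qquad \cL\psi=-r^k\om,\qquad\text{where}\quad
\cL=\p_r^2-\frac kr\p_r+\p_z^2.
\end{equation}
Conversely, every such Schwartz function defines an admissible field by these formulas. Since $\nabla^j\eta=O((1+\rho)^{-d-j})$, we have
\begin{equation}\label{Decay}
|u|=O\big((1+\rho)^{-d}\big),\qquad u_r/r=\eta_z=O\big((1+\rho)^{-d-1}\big).
\end{equation}
If $u$ is anti-parallel, then $u_r$ is even in $z$, while $u_z$ and $\psi$ are odd. By reflection of the Newtonian kernel, $\psi\geq0$ on $\Pi$.

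Besides $K$ and $I$, we will use
\begin{gather*}
K_r=\int_\Pi r^ku_r^2,\qquad K_z=\int_\Pi r^ku_z^2,\\
Z=\int_\Pi z\,\om,\qquad J=\int_\Pi r^{k/2}z\,\om,\qquad M=\int_\Pi r^{k+1}z\,\om.
\end{gather*}
We write $K[v]$, $J[v]$, and so on when the field needs to be specified. For anti-parallel fields, $\|u\|_{L^2}^2$ is a dimensional constant times $K$. Since $r^2+s^2\geq(s/z)^2\rho^2$ for $0\leq s\leq z$,
\begin{equation}\label{PhiCompare}
\vp_0\leq z\rho^k\leq(k+1)\vp_0\quad\text{on }\Pi.
\end{equation}
Finally, we recall Hardy's inequality: if $h(0)=0$, then
\begin{equation}\label{Hardy}
\int_0^\infty h(s)^2s^{-k-2}\diff s\leq\frac4{(k+1)^2}\int_0^\infty h'(s)^2s^{-k}\diff s.
\end{equation}

\section{Moments of the vorticity}\label{MomentSection}

\subsection{Preliminaries}

For admissible $u^0$ and $\nu\geq0$, the classical local theory \cite[Chapter 3]{MB} gives a unique maximal solution, which belongs to $C([0,T_{max});H^s)$ for every $s$.

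\begin{proposition}
The field $u(t)$ is admissible for all $0\leq t<T_{max}$, and \eqref{Decay} holds locally uniformly in time. If $u^0$ is anti-parallel, so is $u(t)$.
\end{proposition}

\begin{proof}
The symmetries persist by uniqueness. The functions $\p_iu_j-\p_ju_i$ solve a linear transport-diffusion system whose coefficients are bounded, with all derivatives, on compact time intervals. Energy estimates with polynomial weights show that they remain bounded in the Schwartz class on such intervals. Finally, by \eqref{VortEq}, the function $\zeta=\om/r$ satisfies
\[
\p_t\zeta+u_r\zeta_r+u_z\zeta_z=(k-1)\frac{u_r}r\zeta+\nu\Delta_{\R^{d+2}}\zeta.
\]
The coefficients are bounded. In the odd case, $\zeta$ and $u_z$ vanish on $z=0$. The maximum principle, or the method of characteristics if $\nu=0$, shows that $\zeta\geq0$ on $\{z>0\}$ is preserved.
\end{proof}

\subsection{The moment identity}

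\begin{proposition}\label{MomentProp}
Let $u^0$ be anti-parallel. Let $\vp\in C^1(\overline\Pi)$ be smooth for $r>0$, with
\[
|\nabla\vp|+r|\nabla^2\vp|=O\big((1+\rho)^{k+1}\big),\qquad \vp_{rz}=O\big((1+\rho)^k\big).
\]
Then
\begin{equation}\label{Moment1}
\ddt\int_\Pi\vp\,\om=\int_\Pi\om\,u\cdot\nabla\vp
+\nu\int_\Pi\om\,\cL\vp
-\nu(k+1)\int_0^\infty\vp\,\om_r\big|_{r=0}\diff z
-\nu\int_0^\infty\vp\,\om_z\big|_{z=0}\diff r,
\end{equation}
and
\begin{equation}\label{Moment2}
\int_\Pi\om\,u\cdot\nabla\vp=-\int_\Pi Q[\vp]
-\frac12\int_0^\infty\vp_zu_z^2\big|_{r=0}\diff z
+\frac12\int_0^\infty\vp_ru_r^2\big|_{z=0}\diff r,
\end{equation}
where
\begin{equation}\label{Q}
Q[\vp]=\frac kr\,u_r(\vp_zu_r-\vp_ru_z)+\vp_{rz}(u_z^2-u_r^2)+(\vp_{rr}-\vp_{zz})u_ru_z.
\end{equation}
For general admissible data, the same identities hold on the half-plane $\{r>0\}$, without the terms at $z=0$.
\end{proposition}

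\begin{proof}
To get \eqref{Moment1}, multiply \eqref{VortEq} by $\vp$ and integrate by parts. Here $\om=0$ on $\p\Pi$, and $\om_r+k\om/r\to(k+1)\om_r(0,z)$ as $r\to0$.

Next, the constraint $\p_ru_r+ku_r/r+\p_zu_z=0$ gives
\begin{align*}
u_r\om&=\p_r(u_ru_z)+\tfrac12\p_z(u_z^2-u_r^2)+\tfrac kr u_ru_z,\\
u_z\om&=\tfrac12\p_r(u_z^2-u_r^2)-\p_z(u_ru_z)-\tfrac kr u_r^2.
\end{align*}
Multiply these by $\vp_r$ and $\vp_z$ respectively and integrate by parts, using $u_r(0,z)=0$ and $u_z(r,0)=0$. This yields \eqref{Moment2}. By \eqref{Decay}, $Q[\vp]=O((1+\rho)^{k-2d})$ is integrable, and there are no contributions from infinity.
\end{proof}

Note that $\om_r(0,z)\geq0$ and $\om_z(r,0)\geq0$ for $r,z>0$, because $\om\geq0$ on $\Pi$ and $\om=0$ on $\p\Pi$.

We now record three special cases. For $\nu=0$, the monotonicity of $Z$ is from \cite{CJ,MT}, that of $I$ in three dimensions is from \cite{CFQ}, and the identity for $M$ is from \cite{MT}.

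\begin{corollary}\label{MomentCor}
Let $u^0$ be anti-parallel. For all $\nu\geq0$,
\begin{align}
-Z'&\geq k\int_\Pi\frac{u_r^2}r,\label{Zdot}\\
-I'&=\cD:=k\int_\Pi\frac{\rho^k}r\,u_\perp^2+\frac12\int_0^\infty z^ku_z(0,z)^2\diff z
+\nu\int_0^\infty z^{k+1}\om_r(0,z)\diff z.\label{Idot}
\end{align}
In particular, $I(t)\leq I_0$ and $\int_0^{T_{max}}\cD\diff t\leq I_0$. If $\nu=0$, then
\begin{equation}\label{Mdot}
M'=K_0-dK_z.
\end{equation}
\end{corollary}

\begin{proof}
We have $\cL z=0$ and $Q[z]=ku_r^2/r$, which gives \eqref{Zdot}.

Next, $\p_z\vp_0=\rho^k$ and $\cL\rho^k=0$. Since $\cL\vp_0$ is odd in $z$, it follows that $\cL\vp_0=0$. The coefficient of $u_ru_z$ in $Q[\vp_0]$ is therefore $-2\p_z^2\vp_0=-2kz\rho^{k-2}$, and
\[
Q[\vp_0]=\frac{k\rho^{k-2}}r\left(z^2u_r^2-2rz\,u_ru_z+r^2u_z^2\right)=\frac{k\rho^k}r\,u_\perp^2.
\]
Together with $\vp_0(r,0)=0$ and $\vp_0(0,z)=z^{k+1}/(k+1)$, this gives \eqref{Idot}.

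Finally, $Q[r^{k+1}z]=r^k((k+1)u_z^2-u_r^2)$, and $K_r+K_z=K_0$ when $\nu=0$.
\end{proof}

\section{Estimates for vorticities with a sign}\label{SignSection}

Time plays no role in this section, and $u$ denotes an arbitrary anti-parallel field.

\subsection{Two planar inequalities}

The first lemma is a form of the cancellation behind Delort's existence theorem for vortex sheets \cite{Delort}.

\begin{lemma}\label{DelortLemma}
Let $g\in H^1(\R^2)$ have compact support, with $\Delta g\in L^1$. Then
\[
\left|\int_{\R^2}(\p_2g)^2-(\p_1g)^2\right|\leq\frac1{4\pi}\|\Delta g\|_{L^1(\R^2)}^2.
\]
\end{lemma}

\begin{proof}
By mollification we may take $g$ smooth. The function $\Phi(y)=\frac1{8\pi}|y|^2\log|y|$ is a fundamental solution of $\Delta^2$, and
\[
h=(\p_1^2-\p_2^2)\Phi=\frac{y_1^2-y_2^2}{4\pi|y|^2}.
\]
The integral in question equals $\int g\,(\p_1^2-\p_2^2)g=\int g\,(h*\Delta^2g)=\int\Delta g\,(h*\Delta g)$, and $|h|\leq\frac1{4\pi}$.
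\end{proof}

Let $B_s$ be the disc of radius $s$ about the origin of $\R^2$.

\begin{lemma}\label{LocalLemma}
Suppose $f\in C^2(\overline{B_2})$ and $\Delta f\leq|f|$. Then for every unit vector $e$,
\[
\int_{B_1}|\nabla f|^2\leq4\int_{B_2}(e\cdot\nabla f)^2+C\int_{B_2}f^2.
\]
\end{lemma}

\begin{proof}
The hypothesis implies $|\Delta f|\leq2|f|-\Delta f$. Testing against a nonnegative cutoff gives $\|\Delta f\|_{L^1(B_{7/4})}\leq C\|f\|_{L^1(B_2)}$. On $B_{7/4}$, the function $f$ is the logarithmic potential of $\mathbf 1_{B_{7/4}}\Delta f$ plus a harmonic function, so we also have $\|\nabla f\|_{L^1(B_{3/2})}\leq C\|f\|_{L^1(B_2)}$.

Let $g=\chi f$, where $\chi\in C_c^\infty(B_{3/2})$, $0\leq\chi\leq1$, and $\chi=1$ on $B_1$. Then $\|\Delta g\|_{L^1}\leq C\|f\|_{L^2(B_2)}$. After a rotation, Lemma \ref{DelortLemma} gives
\[
\int|\nabla g|^2\leq2\int(e\cdot\nabla g)^2+C\int_{B_2}f^2
\leq4\int_{B_2}(e\cdot\nabla f)^2+C\int_{B_2}f^2.\qedhere
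\]
\end{proof}

We will apply these lemmas to $f=r^{-k/2}\psi$. By \eqref{Stream}, with $\Delta=\p_r^2+\p_z^2$ and $\kappa=k(k+2)/4$,
\begin{equation}\label{fEq}
\Delta f=\kappa\frac f{r^2}-r^{k/2}\om,\qquad
r^{k/2}u_r=f_z,\qquad r^{k/2}u_z=-f_r-\frac{k}{2r}f.
\end{equation}
Along rays from the origin,
\begin{equation}\label{Ray}
\p_\rho\psi=-r^ku_\perp,\qquad \p_\rho f=-r^{k/2}u_\perp-\frac k{2\rho}f.
\end{equation}

\subsection{Coercivity}

\begin{proposition}\label{Coercive}
Every anti-parallel field satisfies
\[
\int_\Pi rz^2\rho^{k-4}|u|^2\leq C\int_\Pi\frac{\rho^k}r\,u_\perp^2.
\]
\end{proposition}

\begin{proof}
Let $Y$ be the integral on the right, which is finite by \eqref{Decay}. Set
\[
\delta=\frac{rz}\rho\leq\min(r,z),\qquad V=\rho^{k-2}r^{-k-1},\qquad X=\int_\Pi\delta^2V|\nabla f|^2.
\]
Note that $\delta^2Vr^k=rz^2\rho^{k-4}$ and $\rho^2Vr^k=\rho^k/r$.

Applying \eqref{Hardy} to $\psi$ on each ray and using \eqref{Ray}, we find
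\begin{equation}\label{Lower1}
\int_\Pi Vf^2=\int_0^{\pi/2}(\cos\theta)^{-2k-1}\int_0^\infty\psi^2\rho^{-k-2}\diff\rho\diff\theta\leq CY.
\end{equation}
Since $\delta\leq\rho$, it follows from \eqref{Ray} and \eqref{Lower1} that
\begin{equation}\label{Lower2}
\int_\Pi\delta^2V(\p_\rho f)^2\leq CY.
\end{equation}
By \eqref{fEq}, the quantities $r^{k/2}|u|$ and $|\nabla f|$ differ by at most $k|f|/(2r)$. As $\delta\leq r$, \eqref{Decay} and \eqref{Lower1} show that $X$ is finite and that it suffices to prove $X\leq CY$.

Take $0<\epsilon\leq\frac18$ with $4\kappa\epsilon^2\leq1$. For $y\in\Pi$, let $D_y\subset D_y'\subset\Pi$ be the discs centred at $y$ with radii $\epsilon\delta(y)$ and $2\epsilon\delta(y)$. On $D_y'$, each of $r,z,\rho$ lies between $\frac34$ and $\frac54$ times its value at $y$. Hence $\frac13\leq\delta/\delta(y)\leq3$ and $C^{-1}\leq V/V(y)\leq C$ there. Also, the unit radial vector differs from $e=y/|y|$ by at most $4\epsilon$ on $D_y'$.

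Because $\om\geq0$, \eqref{fEq} gives $\epsilon^2\delta(y)^2\Delta f\leq|f|$ on $D_y'$. Rescaling Lemma \ref{LocalLemma}, we obtain
\[
\int_{D_y}|\nabla f|^2\leq\int_{D_y'}\left(8(\p_\rho f)^2+128\epsilon^2|\nabla f|^2+\frac{Cf^2}{\epsilon^2\delta^2}\right).
\]
Multiply by $\epsilon^{-2}V(y)$ and integrate over $y\in\Pi$. For a fixed point $q\in\Pi$, the set $\{y:q\in D_y\}$ contains the disc of radius $\epsilon\delta(q)/3$ about $q$. The set $\{y:q\in D_y'\}$ is contained in the disc of radius $6\epsilon\delta(q)$ about $q$. Fubini's theorem therefore gives
\[
X\leq C\int_\Pi\delta^2V(\p_\rho f)^2+C\epsilon^2X+C\epsilon^{-2}\int_\Pi Vf^2,
\]
with $C$ independent of $\epsilon$. Fix $\epsilon$ so small that $C\epsilon^2\leq\frac12$, and apply \eqref{Lower1} and \eqref{Lower2}.
\end{proof}

\subsection{Bounds on the velocity by moments}

The next estimate uses the idea of Strauss's radial lemma \cite{Strauss}.

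\begin{proposition}\label{LowFreq}
Every anti-parallel field satisfies $\|P_{\leq N}u\|_{L^2}\leq CNJ$ for all $N>0$.
\end{proposition}

\begin{proof}
The field $b=P_{\leq N}u$ is smooth and divergence free, and it has the same symmetries as $u$. It is reproduced by convolution with a Schwartz kernel at scale $1/N$, so by Cauchy--Schwarz,
\[
|b(x)|^2\leq CN^d\int_{\R^d}(1+N|x-y|)^{-d-1}|b(y)|^2\diff y.
\]
The left side is constant on the $k$-sphere of radius $r$ obtained by rotating $x$ about the axis. A ball of radius $s$ contains a fraction at most $C(s/r)^k$ of this sphere. Hence the average of $(1+N|x-y|)^{-d-1}$ over the sphere is at most $C(Nr)^{-k}$, and
\[
|b(x)|\leq CNr^{-k/2}\|b\|_{L^2}.
\]
Let $\beta=r^k\int_0^z(b\cdot e_r)(r,s)\diff s$. Then $r^kb=\beta_ze_r-\beta_re_z$, and $|\beta|\leq CN\|b\|_{L^2}\,r^{k/2}z$ on $\Pi$. Integrating by parts, which is justified by \eqref{Decay}, we get
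\[
\|b\|_{L^2}^2=\int_{\R^d}u\cdot b\diff x=C\int_\Pi(u_r\beta_z-u_z\beta_r)=C\int_\Pi\beta\,\om\leq CNJ\|b\|_{L^2}.\qedhere
\]
\end{proof}

\begin{proposition}\label{Anisotropy}
Every anti-parallel field satisfies
\[
K_r-K_z\leq\frac2\pi\left(\int_\Pi r^{k/2}\om\right)^2.
\]
\end{proposition}

\begin{proof}
Let $m=\int_\Pi r^{k/2}\om$. The function $f=r^{1+k/2}\eta$ is nonnegative on $\Pi$ and vanishes on $\p\Pi$. Its gradient vanishes at $r=0$, and $|f|/\rho+|\nabla f|=O(\rho^{-2-k/2})$ at infinity. Hence
\[
\int_\Pi\Delta f=-\int_0^\infty f_z(r,0)\diff r\leq0.
\]
By \eqref{fEq}, this means $\kappa\int_\Pi f/r^2\leq m$, and so $\int_\Pi|\Delta f|\leq2m$.

Extend $f$ oddly in $z$ and by zero to $r<0$. The Laplacian of the extension has $L^1$ norm at most $4m$. Cutting off at a large radius and passing to the limit in Lemma \ref{DelortLemma}, we obtain $2\int_\Pi(f_z^2-f_r^2)\leq4m^2/\pi$. Finally, \eqref{fEq} and an integration by parts give
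\[
K_r=\int_\Pi f_z^2,\qquad K_z=\int_\Pi\left(f_r^2+\kappa\frac{f^2}{r^2}\right).\qedhere
\]
\end{proof}

We will apply the last two propositions to the part of the vorticity far from the origin. The remaining part is controlled by the local energy. Fix a smooth nonincreasing function $\chi_0$ with $\chi_0=1$ on $[0,1]$ and $\chi_0=0$ on $[2,\infty)$.

\begin{lemma}\label{Split}
Let $L>0$ and $\chi=\chi_0(\rho/L)$. Write $u=v+w$, where $v$ and $w$ are the anti-parallel fields with vorticities $\chi\om$ and $(1-\chi)\om$. Then
\[
\|v\|_{L^2}\leq C\|u\|_{L^2(|x|<2L)},\qquad J[w]\leq CL^{-k/2}I[u].
\]
\end{lemma}

\begin{proof}
Let $\beta$ be the stream function of $v$. Integrating by parts twice,
\begin{align*}
K[v]=\int_\Pi\beta\chi\,\om&=\int_\Pi\big(u_r\p_z(\chi\beta)-u_z\p_r(\chi\beta)\big)\\
&\leq C\|u\|_{L^2(|x|<2L)}\left(\int_\Pi r^{-k}|\nabla(\chi\beta)|^2\right)^{1/2}.
\end{align*}
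Since $|\nabla\chi|\leq C/r$, inequality \eqref{Hardy} in the variable $r$ bounds the last integral by $CK[v]$. This proves the first estimate. The second follows from \eqref{PhiCompare}, because $r^{k/2}\leq L^{-k/2}\rho^k$ when $\rho\geq L$.
\end{proof}

\section{The Morawetz estimate}\label{MorawetzSection}

We use a moment which measures how much of the impulse lies beyond distance $L$. It is bounded by $CI_0$. Its derivative dominates the local energy, up to errors which Proposition \ref{Coercive} shows to be integrable in time.

\begin{lemma}\label{Multiplier}
Let $\vp=z\rho^kG(\rho)$. Then
\begin{equation}\label{Lphi}
\cL\vp=z\rho^{k-2}\left(2kG+(k+3)\rho G'+\rho^2G''\right),
\end{equation}
and
\begin{multline}\label{Qphi}
\rho^{1-k}Q[\vp]=-\rho G'\cos\theta\;u_\parallel^2
+\left(\rho^2G''+(k+1)\rho G'-2kG\right)\sin\theta\;u_\parallel u_\perp\\
+\left((kG+\rho G')\cos\theta+k\big((k+1)G+\rho G'\big)\frac{\sin^2\theta}{\cos\theta}\right)u_\perp^2.
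\end{multline}
\end{lemma}

\begin{proof}
Write $\vp=zg(\rho)$ and $h=g'/\rho$. Then $\vp_r=rzh$, $\vp_z=g+z^2h$, and
\[
\vp_{rr}=zh+\frac{r^2zh'}\rho,\qquad \vp_{rz}=rh+\frac{rz^2h'}\rho,\qquad \vp_{zz}=3zh+\frac{z^3h'}\rho.
\]
Thus $\cL\vp=z(g''+(3-k)g'/\rho)$, and \eqref{Q} becomes
\[
Q[\vp]=\frac{kg}r\,u_r^2-\frac{kzg'}r\,u_ru_\perp+h\left(r(u_z^2-u_r^2)-2zu_ru_z\right)+z\rho h'\,u_\parallel u_\perp.
\]
We have $u_r=u_\parallel\cos\theta-u_\perp\sin\theta$ and
\[
r(u_z^2-u_r^2)-2zu_ru_z=r(u_\perp^2-u_\parallel^2)+2zu_\parallel u_\perp.
\]
Therefore
\begin{multline*}
Q[\vp]=\Big(\frac{kg}\rho-g'\Big)\cos\theta\;u_\parallel^2
+\Big(\rho g''+(1-k)g'-\frac{2kg}\rho\Big)\sin\theta\;u_\parallel u_\perp\\
+\left(g'\cos\theta+k\Big(\frac g\rho+g'\Big)\frac{\sin^2\theta}{\cos\theta}\right)u_\perp^2.
\end{multline*}
Substituting $g=\rho^kG$ gives both formulas.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MorawetzThm}]
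Take $G=\rho/(\rho+L)$ and $\vp=z\rho^kG$. Then
\[
0\leq G\leq1,\qquad 0\leq\rho G'\leq1,\qquad -2\rho G'\leq\rho^2G''\leq0.
\]
By \eqref{Lphi}, $\cL\vp\geq0$ on $\Pi$. The terms at $z=0$ in Proposition \ref{MomentProp} vanish. On the axis, $\vp\leq z^{k+1}$ and $\vp_z\leq(k+2)z^k$, so the terms at $r=0$ are bounded by a multiple of the corresponding terms in \eqref{Idot}. Hence
\[
\ddt\int_\Pi\vp\,\om\geq-\int_\Pi Q[\vp]-C\cD.
\]

In \eqref{Qphi}, we use $\rho^k\cos\theta\geq r^k$, $\rho^{k-1}/\cos\theta=\rho^k/r$, and
\[
2\rho^{k-1}\sin\theta\,|u_\parallel u_\perp|\leq rz^2\rho^{k-4}u_\parallel^2+\frac{\rho^k}r\,u_\perp^2.
\]
Since also $r^kG'\leq\rho^k/r$, this gives
\[
-Q[\vp]\geq r^kG'|u|^2-C\left(rz^2\rho^{k-4}|u|^2+\frac{\rho^k}r\,u_\perp^2\right).
\]
By Proposition \ref{Coercive}, we conclude that
\[
\ddt\int_\Pi\vp\,\om\geq\int_\Pi r^kG'|u|^2-C\cD.
\]
By \eqref{PhiCompare} and Corollary \ref{MomentCor}, we have $0\leq\int_\Pi\vp\,\om\leq(k+1)I_0$ and $\int_0^{T_{max}}\cD\diff t\leq I_0$. Therefore
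\[
\int_0^{T_{max}}\int_\Pi r^kG'|u|^2\diff r\diff z\diff t\leq CI_0.
\]
Since $G'\geq1/(4L)$ for $\rho\leq L$, this proves \eqref{Morawetz}.
\end{proof}

\section{The energy cascade and enhanced dissipation}\label{CascadeSection}

\subsection{Decay of the low frequencies}

\begin{proposition}\label{ZDecay}
Let $\nu\geq0$ and let $u^0\neq0$ be anti-parallel. Then $Z(t)\leq CI_0(I_0t)^{-k/(k+3)}$ for $0<t<T_{max}$.
\end{proposition}

\begin{proof}
Let $L>0$, $S=(0,2L)^2$, and $\chi=\chi_0(r/L)\chi_0(z/L)$. By \eqref{PhiCompare},
\[
\int_\Pi(1-\chi)z\,\om\leq(k+1)L^{-k}I_0.
\]
Integrating by parts and using $u_z=-r^{-k}\psi_r$, we have
\[
\int_\Pi\chi z\,\om=\int_\Pi u_r\,\p_z(z\chi)-\int_\Pi z\psi\,\p_r(r^{-k}\chi_r).
\]
On $S$ we have $|\p_z(z\chi)|\leq C$, $|z\,\p_r(r^{-k}\chi_r)|\leq CL^{-k-1}$, and $|\psi(r,z)|\leq CL^k\int_0^{2L}|u_r(r,s)|\diff s$. By Cauchy--Schwarz and \eqref{Zdot},
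\[
\int_\Pi\chi z\,\om\leq C\int_S|u_r|\leq CL^{3/2}(-Z')^{1/2}.
\]
As long as $Z>0$, we may choose $L^k=2(k+1)I_0/Z$. This gives $-Z'\geq cI_0^{-3/k}Z^{2+3/k}$. Integrating, we find $Z^{-(k+3)/k}\geq cI_0^{-3/k}t$, which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{CascadeThm}]
Since $r^kz\leq\vp_0$, Cauchy--Schwarz gives $J^2\leq ZI_0$. Thus \eqref{CascadePoint} follows from Propositions \ref{LowFreq} and \ref{ZDecay}.

For \eqref{CascadeMean}, split $u=v+w$ as in Lemma \ref{Split} and apply Proposition \ref{LowFreq} to $w$. This gives
\[
\|P_{\leq N}u\|_{L^2}\leq C\|u\|_{L^2(|x|<2L)}+CNL^{-k/2}I_0.
\]
By Theorem \ref{MorawetzThm},
\[
\int_0^t\|P_{\leq N}u\|_{L^2}^2\diff\tau\leq CI_0L+CtN^2L^{-k}I_0^2.
\]
With $L^{k+1}=tN^2I_0$ this becomes
\begin{equation}\label{CascadeInt}
\int_0^t\|P_{\leq N}u\|_{L^2}^2\diff\tau\leq CI_0^{\frac d{d-1}}(N^2t)^{\frac1{d-1}},
\end{equation}
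which is equivalent to \eqref{CascadeMean}.
\end{proof}

\subsection{Decay of the energy}

We combine \eqref{CascadeInt} with a splitting in frequency, as in Schonbek's method \cite{Schonbek}.

\begin{proof}[Proof of Theorem \ref{DissipationThm}]
Let $E(t)=\|u(t)\|_{L^2}^2$ and $\Lambda=I_0^{d/(d-1)}\nu^{-1/(d-1)}$. By Plancherel's theorem,
\[
E\leq\|P_{\leq N}u\|_{L^2}^2+N^{-2}\|\nabla u\|_{L^2}^2.
\]
Fix $t<T_{max}$, take $N^2=4/(\nu t)$, and integrate over $[t/2,t]$. Since $E$ is nonincreasing, \eqref{Energy} and \eqref{CascadeInt} give
\[
\frac t2E(t)\leq C\Lambda+\frac{E(t/2)}{2\nu N^2}=C\Lambda+\frac t8E(t/2).
\]
Thus $F(t)=tE(t)$ satisfies $F(t)\leq2C\Lambda+\frac12F(t/2)$. Since $F$ is bounded near $t=0$, iteration gives $F(t)\leq4C\Lambda$.
\end{proof}

We now prove bounds in the opposite direction when $d=3$. The estimate of the radial moment in the proof follows Egamberganov and Yao \cite{EY}.

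\begin{proposition}\label{SharpProp}
Let $d=3$, $\nu>0$, and let $u^0$ be anti-parallel. Set $A=\|\om^0/r\|_{L^\infty}$ and $P_0=\int_\Pi r^2\om^0$. Then for all $t>0$,
\begin{equation}\label{Loss}
K_0-K(t)\leq2\nu At\left(P_0^{1/2}+(AK_0)^{1/2}t\right)^2.
\end{equation}
Moreover, for each $0<\nu\leq\frac14$ there is an anti-parallel datum with $I_0\leq C$ whose solution satisfies $K(t)\geq c$ for $0\leq t\leq c\nu^{-1/2}$.
\end{proposition}

\begin{proof}
When $k=1$, the maximum principle gives $0\leq\om\leq Ar$ on $\Pi$. Hence $\int_\Pi r\om^2\leq AP$, where $P=\int_\Pi r^2\om$. Since $\cL r^2=0$, \eqref{Moment1} yields
\[
P'\leq2\int_\Pi ru_r\om\leq2(K_0AP)^{1/2}.
\]
Therefore $P^{1/2}\leq P_0^{1/2}+(AK_0)^{1/2}t$. Now \eqref{Loss} follows from $K'=-2\nu\int_\Pi r\om^2\geq-2\nu AP$.

For the second claim, fix a nonzero $\Omega\in C_c^\infty((-1,1)^2)$ which is odd in its second variable and nonnegative where that variable is positive. Let
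\[
R=\nu^{-1/2},\qquad a=R^{-1/2},\qquad \om^0=\frac1a\,\Omega\Big(\frac{r-R}a,\frac za\Big).
\]
With constants independent of $\nu$, we have
\[
I_0\sim1,\qquad J[u^0]\sim a,\qquad \|\nabla u^0\|_{L^2}\sim a^{-1},\qquad A\sim R^{-1/2},\qquad P_0\sim R^{3/2}.
\]
Proposition \ref{LowFreq} with $N=1/a$ gives $K_0\leq C$. On the other hand, with $\beta=a\om^0$,
\[
ca\leq\int_\Pi\beta\,\om^0\leq K_0^{1/2}\left(\int_\Pi\frac{|\nabla\beta|^2}r\right)^{1/2}\leq CaK_0^{1/2},
\]
so $K_0\geq c$. For $t\leq R$, \eqref{Loss} gives $K_0-K(t)\leq C\nu Rt=Ct/R$, and the claim follows.
\end{proof}

\section{Lower bounds on vortex stretching}\label{StretchSection}

The identity \eqref{Mdot} of Miller and Tsai forces $K_r-K_z$ to be positive on average. By the Morawetz estimate, the vorticity responsible for this must lie far from the origin at some time. We then show that it cannot come back.

\begin{proof}[Proof of Theorem \ref{StretchThm}]
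Let $M_0=M(0)$ and
\begin{equation}\label{t0}
t_0=\frac{8M_0}{kK_0}+C_*\frac{I_0}{K_0}\left(\frac{I_0^2}{K_0}\right)^{1/d}.
\end{equation}
Fix $t_0\leq t<T_{max}$, and set $L=\alpha K_0t/I_0$. We will first choose $\alpha$ small and then $C_*$ large, both depending only on $d$.

By \eqref{Mdot}, $K_r-K_z=\frac kdK_0+\frac2dM'$. Since $M\geq0$,
\begin{equation}\label{Step1}
\frac1t\int_0^t(K_r-K_z)\diff\tau\geq\frac kdK_0-\frac{2M_0}{td}\geq\frac{3k}{4d}K_0.
\end{equation}
Split $u=v+w$ as in Lemma \ref{Split}. The values of the quadratic form $K_r-K_z$ at $u$ and at $w$ differ by at most $CK_0^{1/2}\|v\|_{L^2}$. Applying Proposition \ref{Anisotropy} to $w$, we find
\[
K_r-K_z\leq\frac2\pi m(\tau)^2+CK_0^{1/2}\|u(\tau)\|_{L^2(|x|<2L)},\qquad
m(\tau)=\int_{\Pi\cap\{\rho>L\}}r^{k/2}\om(\tau).
\]
By Theorem \ref{MorawetzThm}, the average of the last term over $[0,t]$ is at most $C(K_0I_0L/t)^{1/2}=C\alpha^{1/2}K_0$. Fix $\alpha$ so that this is at most $\frac k{4d}K_0$. Comparing with \eqref{Step1}, we obtain a time $s\in[0,t]$ with
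\begin{equation}\label{Step2}
m(s)\geq cK_0^{1/2}.
\end{equation}

Now let $\vp(r)=r^{k/2}(1-\chi_0(4r/L))$. This function is nondecreasing, vanishes for $r\leq L/4$, and equals $r^{k/2}$ for $r\geq L/2$. If $\rho>L$ and $r<L/2$, then $z>L/2$, so $r^{k/2}\leq2L^{-d/2}z\rho^k$. Hence
\[
\int_\Pi\vp\,\om(s)\geq m(s)-CI_0L^{-d/2}.
\]
By Proposition \ref{MomentProp},
\[
\frac{\diff}{\diff\tau}\int_\Pi\vp\,\om=\frac12\int_0^\infty\vp'u_r(r,0)^2\diff r-\int_\Pi\Big(\vp''-\frac kr\vp'\Big)u_ru_z\geq-CK_0L^{-1-d/2},
\]
where we used $|\vp''|+|\vp'|/r\leq CL^{-2-k/2}r^k$. Integrate from $s$ to $t$. Since $K_0t=I_0L/\alpha$, \eqref{Step2} gives
\[
\int_{\Pi\cap\{r>L/4\}}r^{k/2}\om(t)\geq cK_0^{1/2}-CI_0L^{-d/2}.
\]
Because $L\geq\alpha C_*(I_0^2/K_0)^{1/d}$, the last term is at most $\frac c2K_0^{1/2}$ when $C_*$ is large. This proves \eqref{Stretch}.

It follows that $\int_\Pi r^j\om\gtrsim t^{j-k/2}$ for every $j\geq k/2$. The case $j=k+1$ is the bound on the radial moment, and $j=k$ is the bound on $\|\om\|_{L^1}$. If $\om^0$ has compact support, then the volume of $\{\om(t)\neq0\}$ is finite and constant in time. H\"older's inequality then gives the bound for all $p$.
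\end{proof}

\begin{corollary}\label{PatchCor}
Let $d=3$, and let $U\subset\Pi$ be a bounded set of positive measure. Let $u$ be the solution of the Euler equation in the class of \cite{UY} with $\om^0$ odd in $z$ and $\om^0=r\mathbf 1_U$ on $\Pi$. Then $\|\om(t)\|_{L^\infty}\geq cK_0t/I_0$ for all $t>t_0$.
\end{corollary}

\begin{proof}
Approximate $\mathbf 1_U$ almost everywhere by functions in $C_c^\infty(\Pi;[0,1])$ with supports in a fixed bounded set, and extend them oddly. The corresponding values of $K_0$, $I_0$ and $M_0$ converge. By the a priori bounds and uniqueness in \cite{UY}, at each time the approximate vorticities are uniformly bounded, have uniformly bounded supports, and converge weakly to $\om(t)$. Hence \eqref{Stretch} holds for $u$. Since $\om=r$ on the transported patch, the result follows.
\end{proof}

\section{Local energy decay for general data}\label{GeneralSection}

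Without a sign, we can only use bounded multipliers. Multipliers of this kind were used on finite time intervals by Chae and Imanuvilov \cite{CI}. Our use of them for long times resembles the argument of Mu\~noz and Ponce \cite{MP} for the KdV equation.

\begin{proof}[Proof of Theorem \ref{GeneralThm}]
In this proof, $C$ may depend on $u^0$ and $R$. Let $H=\{r>0\}$, with measure $\diff r\diff z$.

We begin with some bounds which are uniform in time. Since $\om/r^k$ is transported by a volume preserving flow, $\Gamma=\int_H|\om|$ is constant and $|\om|\leq Cr^k$. Conservation of energy and interior estimates for the div-curl system on unit balls give $|u|\leq C$ for $r\leq2R$. As $\psi=-\int_0^rs^ku_z(s,z)\diff s$, we also have $|\eta|\leq C$ there.

Integrating the Newtonian kernel of $\R^{d+2}$ in $z$ produces that of $\R^{d+1}$. Hence $\int_\R|\eta|\diff z$ is bounded by the Newtonian potential in $\R^{d+1}$ of the nonnegative radial function $r^{-1}\int_\R|\om|\diff z$. This potential is largest at the origin, and so
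\begin{equation}\label{EtaL1}
\int_\R|\eta(r,z)|\diff z\leq\frac\Gamma{d-1}.
\end{equation}

Next we estimate $u_r$. Apply Proposition \ref{MomentProp} on $H$ with $\vp=\tanh(z/L)$, and let $W=\cosh^{-2}(z/L)$. Then $\vp_z=W/L$ and $|\vp_{zz}|\leq2W/L^2$, so
\[
L\ddt\int_H\vp\,\om\leq-\int_HW\Big(\frac{ku_r^2}r-\frac2L|u_ru_z|\Big)
\leq-\frac12\int_HW\frac{u_r^2}r+\frac2{L^2}\int_HWru_z^2.
\]
The last integral is at most $CL$, by the bound $|u|\leq C$ for $r\leq1$ and by the energy for $r\geq1$. Let $S=\{0<r<2R,\ |z|<2L\}$ and $D=\int_Su_r^2/r$. Since $|\int_H\vp\,\om|\leq\Gamma$, we obtain
\begin{equation}\label{DMean}
\frac1T\int_0^TD\diff t\leq C\left(\frac LT+\frac1L\right).
\end{equation}

It remains to bound the local energy in terms of $D$. For each $r$, \eqref{EtaL1} and the fundamental theorem of calculus give
\[
\sup_{|z|<2L}|\eta|^{3/2}\leq CL^{-3/2}+\frac32\int_{-2L}^{2L}|\eta|^{1/2}|\eta_z|\diff z
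\leq CL^{-3/2}+C\left(\int_{-2L}^{2L}\eta_z^2\diff z\right)^{1/2}.
\]
Using \eqref{EtaL1} again, together with $\eta_z=u_r/r$, we deduce that
\[
\int_Sr\eta^4\leq C(D+L^{-3}).
\]
Let $\chi=\chi_0(r/R)\chi_0(|z|/L)$. Integration by parts gives
\[
\int_H\chi^2r^k|u|^2=\int_H\chi^2\psi\,\om-2\int_H\chi\psi\,(u_r\chi_z-u_z\chi_r).
\]
By Young's inequality and then H\"older's inequality,
\[
\int_H\chi^2r^k|u|^2\leq C\int_Sr|\eta|\,(|\om|+|\eta|)\leq C(D+L^{-3})^{1/4}.
\]
In the last step we used that $|\om|+|\eta|$ is bounded in $L^1(S)\cap L^\infty(S)$, uniformly in $L$ and $t$. Jensen's inequality and \eqref{DMean} now give \eqref{General}.

Finally, if a nonzero orbit were precompact in $L^2$, then some fixed ball would contain half of the energy at all times. This contradicts \eqref{General} with $L=T^{1/2}$ and $T\to\infty$.
\end{proof}

\end{document}
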